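\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thrm]{Definition}
\theoremstyle{remark}
\newtheorem{rmrk}[thrm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hh}{\mathscr H}
\newcommand{\Ss}{\mathscr S}
\newcommand{\Ww}{\mathscr W}
\newcommand{\Dd}{\mathscr D}
\newcommand{\Ff}{\mathscr F}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\bw}{\mathbf w}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Simplex junctions in the optimal partition problem]{The structure of the free boundary near simplex junctions in the optimal partition problem}
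\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study optimal partitions for Dirichlet eigenvalues, and harmonic maps into trees, near points where $N$ phases meet like the cells of the cone over a regular simplex. For every $N$, and in every dimension $n\ge N-1$, we prove that the blowup is unique and that the partition is locally a $C^{1,\alpha}$ deformation of the cone. Earlier results concern $N\le4$. The main step is the classification, in Gaussian space, of all Jacobi fields of the simplex cone whose homogeneity does not exceed that of the cone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Free boundary problems with many competing phases have received much attention over the past twenty years. They describe segregation in population dynamics and in Bose--Einstein condensates, and they underlie a basic question of spectral geometry. This paper is concerned with the points of the free boundary at which several phases come together. Given a bounded open set $\Omega\subset\R^n$ and $M\ge2$, the \emph{optimal partition problem} consists in minimizing
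\[
\lambda_1(\Omega_1)+\dots+\lambda_1(\Omega_M)
\]
among disjoint open subsets of $\Omega$, where $\lambda_1$ is the first Dirichlet eigenvalue. By the work of Conti, Terracini and Verzini \cite{CTV} and of Caffarelli and Lin \cite{CL1}, a minimizer exists. Its suitably normalized eigenfunctions $u_i\ge0$, extended by zero, are continuous in $\Omega$ and satisfy
\begin{equation}\label{sys}
\begin{cases}
u_iu_j=0\quad (i\ne j),\qquad -\Delta u_i\le\lambda_1(\Omega_i)u_i,\\[2pt]
-\Delta\big(u_i-\sum_{j\ne i}u_j\big)\ge\lambda_1(\Omega_i)u_i-\sum_{j\ne i}\lambda_1(\Omega_j)u_j.
\end{cases}
\end{equation}
The same system arises when one minimizes the largest of the eigenvalues \cite{HHT}. With zero right-hand sides, it describes the energy minimizing maps into a tree with $M$ edges and one vertex \cite{GS,CL2}.

The free boundary $\{u=0\}$ is a $C^{1,\alpha}$ hypersurface outside a closed set of codimension at least two \cite{CL2,TT}, and Alper \cite{A} showed that this singular set is rectifiable. A description of the partition near a singular point has been obtained for special blowups. Ognibene and Velichkov \cite{OV} proved that near a triple junction the free boundary is made of three $C^{1,\alpha}$ sheets with a common edge; see also \cite{DSS} for triple junctions in problems of obstacle type. The tetrahedral junction of four phases is the subject of the recent preprint \cite{T}. These are the cases $N=3,4$ of the \emph{simplex junction}, in which $N$ phases occupy the cones
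\[
\Cc_i=\{y\in\R^N\mid y_1+\dots+y_N=0,\ y_i>y_j\text{ for all }j\ne i\}.
\]
To our knowledge, for $N\ge5$ even the uniqueness of the blowup at such a junction was open.

In the present paper we settle the problem for all $N$ and all $n\ge N-1$. Our main result, Theorem~\ref{T:structure}, states that if one blowup of $u$ at a point is a simplex junction, then the blowup is unique and is approached at a power rate. Furthermore, near that point a $C^{1,\alpha}$ diffeomorphism carries the phases of $u$ onto the cones $\Cc_i\times\R^{n-N+1}$. This is the counterpart, in every codimension, of Taylor's description of soap films \cite{Ta}; for minimal surfaces near cylindrical and polyhedral cones see also \cite{Si,CES}.

For $N\le4$ the linearized problem lives on a circle, or on a two-dimensional sphere with four branch points. For general $N$ one meets the following difficulties: a) the homogeneity of the junction is not explicit, while the number of symmetry types of Jacobi fields grows with $N$; b) since three cells meet along each edge, the linearized operator does not preserve positivity; and c) the free boundary has strata of every codimension up to $N-1$, and these must be straightened simultaneously.

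To overcome a) and b) we regard homogeneous solutions as eigenfunctions of the Ornstein--Uhlenbeck operator, as in the classical proof of the Friedland--Hayman inequality, see \cite[Chapter 12]{CS}. We then pass to the faces of the cone through a Dirichlet-to-Neumann form, in the spirit of \cite{BCCM}. Reflection positivity, an idea from mathematical physics \cite{FILS}, decouples the faces. A single rotation of the cone provides a strict supersolution for the decoupled problem, and this excludes all but three symmetry types. The most delicate of these three is reduced by Hodge theory to a spectral gap of Brascamp and Lieb \cite{BL}. For c) we use an improvement of flatness argument of the type in \cite{DS}, carried out for a class of models that is preserved when one passes to a lower stratum.

The paper is organized as follows. Section~\ref{S:prelim} fixes the notation, and Section~\ref{S:classes} introduces the solutions and the models. Section~\ref{S:gauss} contains the estimates on a single cell. They are used in Section~\ref{S:jacobi} to classify the Jacobi fields. In Section~\ref{S:blow} we prove the improvement of flatness and the uniqueness of blowups, and in Section~\ref{S:structure} the structure theorem. Two auxiliary lemmas are proved in the appendix.

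\section{Notations and preliminaries}\label{S:prelim}

Let $n\ge2$ and $2\le N\le n+1$. We set $V=\{y\in\R^N\mid\sum y_i=0\}$ and write the points of $\R^n$ as $x=(y,z)\in V\times\R^{n-N+1}$. We let $\pi(x)=y$, and we call $\{y=0\}$ the \emph{spine}. The group $S_N$ permutes the coordinates of $y$, and the transposition $(ij)$ is the reflection across $\{y_i=y_j\}$. Besides the \emph{cells} $\Cc_i$ defined in the introduction, we consider the \emph{faces}
\[
F_{ij}=\{y\in V\mid y_i=y_j>y_k\text{ for all }k\ne i,j\},
\]
and the set $Z$ where at least three coordinates are maximal. The products of these sets with $\R^{n-N+1}$ are denoted by the same letters. Unless otherwise stated, constants $C,c>0$ depend only on $n$, $N$ and the exponent $\alpha$ introduced later.

Let $p=p(y)$ be the continuous, homogeneous, $S_N$-invariant function which is positive and harmonic in the cells, vanishes on their boundaries, and has $\sup_{B_1}p=1$. Its degree is denoted by $\ka=\ka_N$; thus $\ka_2=1$ and $\ka_3=3/2$. Since the cells are convex, $p$ is locally Lipschitz. By odd reflection and the Hopf lemma, from the side of $\Cc_i$ we have
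\begin{equation}\label{grad}
\nabla p=m\,(e_i-e_j)\quad\text{on }F_{ij},
\end{equation}
where $m$ is a smooth, positive, $S_N$-invariant function on the faces.

\begin{dfn}
A function $v$, defined on the part of $\bigcup\Cc_i$ in an open set, is a \emph{Jacobi field} if it is harmonic in each cell and, for all $i\ne j$, the function $v(\one_{\Cc_i}-\one_{\Cc_j})$ extends harmonically across $F_{ij}$.
\end{dfn}

For instance, $p$ and $X\cdot\nabla p$ are Jacobi fields for every Killing field $X$.

The set $Z$ lies in finitely many subspaces of codimension two. Hence there are smooth $S_N$-invariant cutoffs $0\le\chi_k\le1$ which vanish near $Z$, are eventually equal to $1$ on any compact set disjoint from $Z$, and satisfy $\nabla\chi_k\to0$ in $L^2_{\rm loc}$. Together with the Caccioppoli inequality, this shows that a bounded Jacobi field has locally finite Dirichlet energy up to $Z$, and is a weak solution there.

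Let $\gamma$ be the standard Gaussian measure on $V$. We use the same symbol for the corresponding weighted surface measure on the faces. Let $L=-\Delta+y\cdot\nabla$, and define
\[
\Hh=\big\{v\ \big|\ v|_{\Cc_i}\in H^1(\Cc_i,\gamma)\text{ for all }i,\text{ and the two traces of $v$ on each face are opposite}\big\}.
\]
We realize $L$ as the self-adjoint operator of the form $\sum_i\int_{\Cc_i}|\nabla v|^2d\gamma$ on $\Hh$. A radial integration by parts gives
\[
\int_{\Cc_i}|y|^2v^2\,d\gamma\le C\int_{\Cc_i}(v^2+|\nabla v|^2)\,d\gamma,
\]
so the spectrum is discrete. Eigenfunctions are smooth up to the faces. They are locally bounded, because $|v|$ is a subsolution in $V$. Consequently, an eigenfunction is the limit in $\Hh$ of its products with invariant cutoffs having compact support in $V\setminus Z$.

A locally bounded Jacobi field which is homogeneous of degree $\mu$ is an eigenfunction with eigenvalue $\mu$. In particular, $\ka$ is the first Dirichlet eigenvalue of $L$ in a cell, with eigenfunction $p$. An open convex cone $D\subsetneq\Cc_i$ has a strictly larger first eigenvalue. We thus have the following maximum principle:
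\begin{equation}\label{MP}
g\in H^1(D,\gamma),\quad Lg=\ka g\text{ in }D,\quad g\ge0\text{ on }\p D\quad\Longrightarrow\quad g\ge0\text{ in }D.
\end{equation}
The next lemma is proved in Section~\ref{S:app}.

\begin{lemma}\label{L:gap}
The second Dirichlet eigenvalue of $L$ in $\Cc_1\subset V$ is strictly larger than $\ka+1$.
\end{lemma}

\section{Classes of solutions}\label{S:classes}

Let $M\ge N$. On $\R^M$ we use the norm $|u|=\sum|u_i|$, and we write $\hat u_i=u_i-\sum_{j\ne i}u_j$.

\begin{dfn}
For $K\ge0$ we say that $u\in\Ss_K(\Omega)$ if $u\in C(\Omega;\R^M)\cap H^1_{\rm loc}$, its components are nonnegative with $u_iu_j=0$ for $i\ne j$, and
\[
\Delta u_i\ge-K|u|,\qquad \Delta\hat u_i\le K|u|\qquad\text{in }\Omega,\quad i=1,\dots,M.
\]
\end{dfn}

Solutions of \eqref{sys} belong to this class with $K=\max_i\lambda_1(\Omega_i)$. The class is preserved by rigid motions and by multiplication by positive constants. The rescaling $u(r\,\cdot)$ replaces $K$ with $Kr^2$. The following is a version of the subharmonicity of the distance between harmonic maps \cite{GS}.

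\begin{lemma}\label{L:dist}
If $u\in\Ss_K(\Omega)$ and $u'\in\Ss_0(\Omega)$, then $\Delta|u-u'|\ge-K|u|$ in $\Omega$.
\end{lemma}

\begin{proof}
Near a point where $u_i>u_i'$ we have $|u-u'|=u_i-\hat u_i'$. Near a point where $u_i'>u_i$ we have $|u-u'|=u_i'-\hat u_i$. So the inequality holds in $\{u\ne u'\}$. It follows that $(|u-u'|-\delta)^+$ satisfies it in $\Omega$ for every $\delta>0$, and we let $\delta\to0$.
\end{proof}

\begin{dfn}[Models]
We denote by $\Ww=\Ww_N$ the set of continuous $S_N$-invariant functions $w$ on $B_2\subset\R^n$ which are positive and harmonic in the cells, vanish on their boundaries, and have $\sup_{B_1}w=1$. For $w\in\Ww$ we let
\[
\bw=(w\one_{\Cc_1},\dots,w\one_{\Cc_N},0,\dots,0).
\]
When $w=p$ this map is denoted by $P=P_N$.
\end{dfn}

The function $\hat\bw_i$ is harmonic across the faces of $\Cc_i$ and superharmonic across the others. Hence $\bw\in\Ss_0(B_2)$. We record three properties of the models.

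\begin{itemize}
\item[(W1)] $C^{-1}p\le w\le Cp$ and $|\nabla w|\le C$ in $B_{3/2}$, and $\Ww$ is compact for locally uniform convergence.
\item[(W2)] If $x_0$ is in the spine and $|x_0|,r\le1/2$, then $b=\sup_{B_r(x_0)}w\ge cr^\ka$ and $b^{-1}w(x_0+r\,\cdot)\in\Ww$.
\item[(W3)] $w=c_0p+w'$, with $C^{-1}\le c_0\le C$ and
\[
r^{-n}\int_{B_r}\big((w')^2+r^2|\nabla w'|^2\big)\le Cr^{2\ka+2},\qquad r\le1.
\]
\end{itemize}

Property (W1) follows from the Carleson estimate and the boundary Harnack principle \cite[Chapter 11]{CS}, together with interior gradient estimates. It implies (W2). For (W3), expand $w$ in homogeneous harmonic functions vanishing on $\p\Cc_1$. Their degrees are Dirichlet eigenvalues of the Ornstein--Uhlenbeck operator in $\Cc_1\times\R^{n-N+1}$. By Lemma~\ref{L:gap} and separation of variables, all degrees except the first are at least $\ka+1$. The bounds on $c_0$ come from (W1).

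\begin{dfn}
A point $x_0$ is a \emph{simplex point of order $N$} for $u$ if there are $r_k\to0$ and $a_k>0$ such that, after a rotation and a relabeling of the phases, $a_k^{-1}u(x_0+r_k\,\cdot)\to P_N$ uniformly in $B_1$.
\end{dfn}

\section{Gaussian estimates on a cell}\label{S:gauss}

In this section $N\ge4$ and we work in $V$. We write $\Cc=\Cc_1$ and $F=F_{12}$, and we let
\[
Q(g,h)=\int_{\Cc}(\nabla g\cdot\nabla h-\ka gh)\,d\gamma.
\]
For any bilinear form we abbreviate $Q(g,g)$ to $Q(g)$.

Let $\Dd$ be the space of traces on $\p\Cc$ of those $g\in H^1(\Cc,\gamma)$ for which $Q(g,p)=0$. This condition depends only on the trace. On $H^1_0(\Cc,\gamma)$ the form $Q$ is nonnegative, and it is coercive on the orthogonal complement of $p$. Therefore each $f\in\Dd$ has an extension $\tilde f$ which minimizes $Q$. It solves $L\tilde f=\ka\tilde f$, and it is unique up to multiples of $p$. The Dirichlet-to-Neumann form
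\[
\Lambda(f,h)=Q(\tilde f,\tilde h),\qquad f,h\in\Dd,
\]
is symmetric and invariant under the permutations fixing the index $1$. It is continuous with respect to the $H^1$ norms of arbitrary extensions. If $h$ is smooth with compact support in the faces, and $f$ is smooth on the faces, then
\begin{equation}\label{green}
\Lambda(f,h)=-\int_{\p\Cc}h\,\p_\nu\tilde f\,d\gamma,
\end{equation}
where $\nu$ is the \emph{inner} normal. A trace which is odd under a transposition fixing $1$ belongs to $\Dd$, and we always choose its extension to be odd as well.

Let $G$ be the group of permutations of $\{3,\dots,N\}$. We denote by $\Ff$ the space of $f\in C_c^\infty(F)$ whose average over $G$ is zero. Functions on a face are extended by zero to the rest of $\p\Cc$. Since $p$ is $G$-invariant, $\Ff\subset\Dd$. If $h$ is a function on $F$ and $k\ge3$, then $h\circ(2k)$ is a function on $F_{1k}$. We define
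\begin{equation}\label{AB}
B_k(f,h)=-\Lambda\big(f,h\circ(2k)\big),\qquad A=2\Lambda-\sum_{k=3}^NB_k.
\end{equation}
These forms are symmetric, and $A$ is $G$-invariant.

\begin{lemma}[Reflection positivity]\label{L:RP}
For $f\in\Ff$ and $k\ge3$ we have $B_k(f)\ge0$.
\end{lemma}

\begin{proof}
Let $f'=f\circ(2k)$. The extension of $f-f'$ is odd under $(2k)$. Restrict it to $\{y_2>y_k\}$, which contains $F$, and reflect it evenly. The result is an extension of $f+f'$ with the same value of $Q$. Hence $4B_k(f)=\Lambda(f-f')-\Lambda(f+f')\ge0$.
\end{proof}

In the rest of the section, \emph{odd} and \emph{even} refer to the transposition $(34)$. We let $\Cc^+$ and $F^+$ be the parts of $\Cc$ and $F$ where $y_3>y_4$.

\begin{lemma}\label{L:pos}
If $f,h\in C_c^\infty(F)$ are odd and nonnegative on $F^+$, then $B_k(f,h)\ge0$ for all $k\ge3$.
\end{lemma}

\begin{proof}
By \eqref{MP} we have $\tilde f\ge0$ in $\Cc^+$, and by \eqref{green}
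\[
B_k(f,h)=\int_{F_{1k}}h\circ(2k)\ \p_\nu\tilde f\,d\gamma.
\]
If $k\ge5$, the integrand is even, and it is nonnegative where $y_3>y_4$. By symmetry $B_4(f,h)=B_3(f,h)$, so it remains to consider $k=3$.

On $F_{13}$ the function $h\circ(23)$ changes sign under $(24)$, and it is nonnegative where $y_2>y_4$. Therefore,
\[
B_3(f,h)=\int_{F_{13}\cap\{y_2>y_4\}}h\circ(23)\ \p_\nu g\,d\gamma,\qquad g=\tilde f-\tilde f\circ(24).
\]
Consider $g$ in the cone $D=\Cc^+\cap\{y_2>y_4\}$. Its boundary values are as follows.
\begin{itemize}
\item It vanishes where $y_2=y_4$, and on $F_{1k}$ for $k=3$ and $k\ge5$.
\item On $F\cap\p D$ it equals $f\ge0$.
\item Where $y_3=y_4<y_2$ we have $\tilde f=0$ and $\tilde f\circ(24)\le0$, so that $g\ge0$.
\end{itemize}
The face $F_{14}$ does not meet $\p D$. By \eqref{MP} we have $g\ge0$ in $D$. Since $g$ vanishes on $F_{13}\cap\{y_2>y_4\}\subset\p D$, it follows that $\p_\nu g\ge0$ there.
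\end{proof}

We can now prove the basic estimate of this section.

\begin{prop}\label{P:odd}
There is a continuous function $\omega>0$ on $F\setminus\{y_3=y_4\}$ such that
\[
A(f)\ge\int_F\omega f^2\,d\gamma\qquad\text{for every odd }f\in C_c^\infty(F).
\]
\end{prop}

\begin{proof}
Let $f_0=(y_3-y_4)m$ on $F$. By \eqref{grad}, the function $-(y_3-y_4)\p_2p\in H^1(\Cc,\gamma)$ has trace $f_0$ on $F$ and zero trace on the other faces. Thus $f_0\in\Dd$. Every odd $f\in C_c^\infty(F)$ can be written as $f=\eta f_0$, with $\eta\in C_c^\infty(F)$ even.

\medskip
\emph{Step 1:} We show that
\begin{equation}\label{gs}
A(\eta f_0)\ge A(f_0,\eta^2f_0).
\end{equation}
Let $g=\tilde f$ and $g_0=\tilde f_0$. By \eqref{MP} and the strong maximum principle, $g_0>0$ and $|g|\le\|\eta\|_\infty\,g_0$ in $\Cc^+$. Hence $g^2/g_0$ is an $H^1$ extension of $\eta^2f_0$. Picone's identity
\[
|\nabla g|^2-\nabla g_0\cdot\nabla(g^2/g_0)=g_0^2\,|\nabla(g/g_0)|^2
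\]
gives $\Lambda(\eta f_0)\ge\Lambda(f_0,\eta^2f_0)$.

Next, let $\beta(\zeta,\zeta')=\sum_kB_k(\zeta f_0,\zeta'f_0)$, where $\zeta,\zeta'$ are smooth, even, and constant outside a compact subset of $F$. Using cutoffs and the continuity of $\Lambda$, we infer from Lemma~\ref{L:pos} that $\beta(\zeta,\zeta')\ge0$ when $\zeta,\zeta'\ge0$. In particular,
\[
|\beta(\zeta,\zeta')|\le\|\zeta\|_\infty\|\zeta'\|_\infty\,\beta(1,1).
\]
Take a finite smooth partition of unity $\{\theta_a\}$ on the range of $\eta$, choose $t_a\in\operatorname{supp}\theta_a$, and let $\zeta_a=\theta_a\circ\eta$. Since $2t_at_b\le t_a^2+t_b^2$, we have
\[
\beta\Big(\sum t_a\zeta_a,\sum t_a\zeta_a\Big)\le\beta\Big(1,\sum t_a^2\zeta_a\Big).
\]
Refining the partition we obtain $\beta(\eta,\eta)\le\beta(1,\eta^2)$. This proves \eqref{gs}.

\medskip
\emph{Step 2:} We show that $f_0$ is a strict supersolution. Let $s=y_1-y_2$ and $t=y_3-y_4$, and consider the rotation derivative
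\[
q=t(\p_1-\p_2)p-s(\p_3-\p_4)p.
\]
It belongs to $H^1(\Cc,\gamma)$, it is odd, and $Lq=\ka q$. If $p$ is continued across $F$ by odd reflection, then $q$ becomes invariant under $(12)$. Hence $\p_\nu q=0$ on $F$, and $\Lambda(q,h)=0$ for $h\in\Ff$.

By \eqref{AB} we have $A(f_0,h)=\Lambda(f_1,h)$, where $f_1=2f_0+\sum_kf_0\circ(2k)$. Using \eqref{grad}, we compare the boundary values of $f_1$ and $q$:
\[
\begin{array}{c|cccc}
&F_{12}&F_{13}&F_{14}&F_{1k},\ k\ge5\\ \hline
f_1/m&2t&y_2-y_4&y_3-y_2&t\\
q/m&2t&t+s&t-s&t
\end{array}
\]
Recall that $y_3=y_1$ on $F_{13}$ and $y_4=y_1$ on $F_{14}$. It follows that $\psi=q-f_1$ equals $2sm$ on $F_{13}$, equals $-2sm$ on $F_{14}$, and vanishes on the other faces. Thus $\psi$ is odd, and it is nonnegative and nontrivial on $\p\Cc^+$. By \eqref{MP} and the Hopf lemma, $\p_\nu\tilde\psi>0$ on $F^+$. Finally, \eqref{green} gives
\[
A(f_0,\eta^2f_0)=-\Lambda(\psi,\eta^2f_0)=\int_F\frac{\p_\nu\tilde\psi}{f_0}\,f^2\,d\gamma.
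\]
In view of \eqref{gs}, the conclusion holds with $\omega=\p_\nu\tilde\psi/f_0$.
\end{proof}

\section{Classification of Jacobi fields}\label{S:jacobi}

We need one more tool, whose proof is deferred to Section~\ref{S:app}. Let $d$ be the closure in $L^2(\Cc_1,\gamma)$ of the exterior derivative on compactly supported smooth forms, and let $d^*$ be its adjoint. We call a form \emph{relative} if its coefficients are in $H^1(\Cc_1,\gamma)$ and its tangential part vanishes on the faces.

\begin{lemma}\label{L:gaffney}
A $k$-form $\xi$ belongs to the domains of both $d$ and $d^*$ if and only if it is relative. In this case,
\begin{equation}\label{weitz}
\|d\xi\|^2+\|d^*\xi\|^2=\|\nabla\xi\|^2+k\|\xi\|^2,
\end{equation}
with norms in $L^2(\Cc_1,\gamma)$.
\end{lemma}

\begin{thrm}[Nondegeneracy of the simplex cone]\label{T:spec}
Let $N\ge2$. The only eigenvalues of $L$ on $\Hh$ which do not exceed $\ka$ are $\ka-1$ and $\ka$. The corresponding eigenspaces are
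\[
\{\p_ep\mid e\in V\}\qquad\text{and}\qquad\{cp+(Oy)\cdot\nabla p\mid c\in\R,\ O\in\mathfrak{so}(V)\}.
\]
\end{thrm}

\begin{proof}
The listed functions are homogeneous Jacobi fields, and hence eigenfunctions. The group $S_N$ acts on $\Hh$ by composition, and the action commutes with $L$. It thus suffices to consider an irreducible subspace $W$ of an eigenspace with eigenvalue $\mu\le\ka$, and to show that it consists of listed functions. Recall that $V$ and, for $N\ge3$, $\bigwedge^2V$ are irreducible.

\medskip
\emph{Case 1: $W$ is the trivial representation.} The two traces of an invariant function on a face are both equal and opposite, so they vanish. Hence $\mu=\ka$ and $W=\R p$.

\medskip
\emph{Case 2: $W\cong\bigwedge^2V$.} Let $\Hh'$ consist of the functions in $\Hh$ which change sign under the transpositions of $\{1,2,3\}$ and are invariant under the permutations of $\{4,\dots,N\}$. The element $(e_1-e_2)\wedge(e_2-e_3)$ has these symmetries, so $W\cap\Hh'\ne\{0\}$.

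A fundamental domain for these symmetries is the convex cone
\[
D=\{y_1>y_2>y_3,\ y_4>\dots>y_N\}.
\]
It meets only $\Cc_1$ and, if $N\ge4$, $\Cc_4$. The map $v\mapsto v(\one_{\Cc_1}-\one_{\Cc_4})$ identifies $\Hh'$ with the functions in $H^1(D,\gamma)$ that vanish on the parts of $\p D$ where $y_2=y_3$, or $y_1=y_2<y_4$, or $y_4=y_5>y_1$. This is a scalar mixed problem in a connected domain. Its first eigenvalue is therefore simple, and it is the only one with a nonnegative eigenfunction.

Now consider the rotation derivative
\[
q=(y_2-y_3)\p_1p+(y_3-y_1)\p_2p+(y_1-y_2)\p_3p\in\Hh'.
\]
We determine its sign by \eqref{grad} and \eqref{MP}.
\begin{itemize}
\item On the boundary of $\Cc_1\cap\{y_2>y_3\}$ it equals $2m(y_1-y_3)$ on $F_{12}$, $m(y_2-y_3)$ on $F_{1k}$ for $k\ge4$, and $0$ where $y_2=y_3$. So $q\ge0$ in this cone.
\item On the boundary of $\Cc_4\cap\{y_1>y_2>y_3\}$ it equals $-m(y_2-y_3)$ on $F_{14}$, and $0$ elsewhere. So $q\le0$ in this cone.
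\end{itemize}
Hence $q$ is the first eigenfunction in $\Hh'$. We conclude that $\mu=\ka$ and $q\in W$, so that $W$ is the space of rotation derivatives of $p$.

\medskip
\emph{Case 3: $W\cong V$.} Consider an $S_N$-invariant $k$-form on $\bigcup\Cc_i$. The reflection $(ij)$ preserves the tangential part of a form on $F_{ij}$ and reverses its normal part. Therefore the coefficients of our form belong to $\Hh$ exactly when its restriction to $\Cc_1$ is relative. Moreover, any relative form invariant under the stabilizer of $\Cc_1$ is such a restriction. Averaging test forms over the group and using \eqref{weitz}, we see that the coefficients are eigenfunctions of $L$ with eigenvalue $\lambda$ if and only if the restriction is an eigenform of $dd^*+d^*d$ with eigenvalue $\lambda+k$.

An isomorphism $e\mapsto v^e$ from $V$ to $W$ defines an invariant $1$-form $\xi$ by $\xi(y)(e)=v^e(y)$. On $\Cc_1$ it satisfies $(dd^*+d^*d)\xi=(\mu+1)\xi$. Then $d\xi$ and $d^*\xi$ lie in the domain of the Hodge Laplacian and satisfy the same equation. If $d\xi\ne0$, its coefficients span a copy of $\bigwedge^2V$ in $\Hh$ with eigenvalue $\mu-1<\ka$. This is impossible by Case 2. Hence $d\xi=0$, and
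\[
(\mu+1)\xi=d\varphi,\qquad\text{where }\varphi=d^*\xi\in H^1_0(\Cc_1,\gamma),\quad L\varphi=(\mu+1)\varphi.
\]
Since $\varphi\ne0$ and $\mu+1\le\ka+1$, Lemma~\ref{L:gap} shows that $\varphi$ is a multiple of $p$. Thus $\mu=\ka-1$ and $W=\{\p_ep\mid e\in V\}$.

\medskip
\emph{Case 4: $W$ is of any other type.} This requires $N\ge4$, and we show that it cannot occur.

The representation induced by the sign character of $\langle(12)\rangle$ and the trivial character of $G$ is $\bigwedge^2\R^N=V\oplus\bigwedge^2V$. By Frobenius reciprocity, no nonzero element of $W$ is both $G$-invariant and odd under $(12)$. The trace on $F$, from the side of $\Cc_1$, of a function in $\Hh$ equals that of its odd part under $(12)$. It follows that the trace on $F$ of each element of $W$ has zero average over $G$.

Let $v_0\in W$, and let $v=\chi v_0$ with $\chi$ an invariant cutoff compactly supported in $V\setminus Z$. Denote by $\phi_{ij}=-\phi_{ji}$ the trace of $v|_{\Cc_i}$ on $F_{ij}$. Let $f_{ij}\in\Ff$ be its transport to $F$ by a permutation sending $1,2$ to $i,j$. We claim that
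\begin{equation}\label{decouple}
\sum_i\int_{\Cc_i}(|\nabla v|^2-\ka v^2)\,d\gamma\ge\sum_{i<j}A(f_{ij}).
\end{equation}
Indeed, let $\Lambda_i$ be the copy of $\Lambda$ on $\Cc_i$. The left-hand side of \eqref{decouple} is at least
\[
\sum_i\Lambda_i\Big(\sum_{j\ne i}\phi_{ij}\Big)=2\sum_{i<j}\Lambda(f_{ij})+2\sum_i\sum_{\substack{j<k\\ j,k\ne i}}\Lambda_i(\phi_{ij},\phi_{ik}).
\]
We group the cross terms according to the set $\{i,j,k\}$. Consider $\{1,2,3\}$, and let $\sigma$ be the cycle $1\to2\to3\to1$. Define on $F$
\[
h_1=\phi_{12},\qquad h_2=\phi_{23}\circ\sigma,\qquad h_3=\phi_{31}\circ\sigma^2.
\]
On $F$ the maps $\sigma^2$ and $(23)$ coincide, so $\phi_{13}=-h_3\circ(23)$. This gives $\Lambda_1(\phi_{12},\phi_{13})=B_3(h_1,h_3)$. The same computation for $v\circ\sigma$ and $v\circ\sigma^2$ identifies the other two terms. By Lemma~\ref{L:RP}, the total contribution of $\{1,2,3\}$ is
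\[
2\sum_{a<b}B_3(h_a,h_b)=B_3(h_1+h_2+h_3)-\sum_aB_3(h_a)\ge-\sum_aB_3(h_a).
\]
Summing over all triples, each face is charged once for each third index. This proves \eqref{decouple}.

We next apply Proposition~\ref{P:odd}. For $3\le k<l\le N$ let $\Pi_{kl}f=\frac12(f-f\circ(kl))$. The operator $\sum\Pi_{kl}$ comes from the center of the group algebra of $G$. It acts as a positive scalar $t_\tau$ on each nontrivial isotypic component $\tau$. Decompose $f\in\Ff$ as $f=\sum_\tau f^\tau$, where only nontrivial components appear. Since $A$ is $G$-invariant,
\[
A(f)=\sum_\tau\frac1{t_\tau}\sum_{k<l}A(\Pi_{kl}f^\tau)\ge\sum_\tau\frac1{t_\tau}\sum_{k<l}\int_F\omega_{kl}\,(\Pi_{kl}f^\tau)^2\,d\gamma,
\]
where $\omega_{kl}$ is the weight $\omega$ with its indices permuted.

We insert this in \eqref{decouple} and let $\chi\to1$. The left-hand side tends to $(\mu-\ka)\|v_0\|^2\le0$. By Fatou's lemma, all the traces of $v_0$ vanish. Since $\mu\le\ka$, it follows that $v_0$ is a combination of the functions $p\one_{\Cc_i}$. These span the representation $\R\oplus V$, which contradicts the assumption on $W$.
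\end{proof}

Let $\mu_N$ be the smallest eigenvalue of $L$ on $\Hh$ larger than $\ka_N$, and set
\begin{equation}\label{alpha}
\alpha_N=\min\{1,\mu_N-\ka_N\}>0.
\end{equation}
We return to $\R^n$ and restate the theorem in the form needed later.

\begin{cor}\label{C:exp}
Let $v$ be a Jacobi field in $B_1\subset\R^n$ with $|v|\le1$, and let $w\in\Ww$. There exist a Killing field $X$ and a number $a$, with $\sup_{B_1}|X|+|a|\le C$, such that
\[
r^{-n}\int_{B_r}|v-X\cdot\nabla w-aw|^2\le Cr^{2(\ka+\alpha_N)},\qquad0<r\le1.
\]
\end{cor}

\begin{proof}
Consider the spherical Laplacian on the cells of $\p B_1$, with opposite traces on the faces. Expanding in its eigenfunctions, we write any bounded Jacobi field $v$ as a sum of homogeneous ones, orthogonal on every sphere. Each term is an eigenfunction of the Ornstein--Uhlenbeck operator in $V\times\R^{n-N+1}$, with eigenvalue equal to its degree. The eigenvalues in the variable $z$ are the nonnegative integers.

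By Theorem~\ref{T:spec}, the terms of degree at most $\ka$ are thus of the form $\p_ep$, of degree $\ka-1$, and $ap+(Ox)\cdot\nabla p$ with $O\in\mathfrak{so}(n)$, of degree $\ka$. Note that the latter include the functions $z_k\p_ep$. All other terms have degree at least $\ka+\alpha_N$. If $\Pi v$ denotes the sum of the terms of degree at most $\ka$, then
\[
r^{-n}\int_{B_r}|v-\Pi v|^2\le Cr^{2(\ka+\alpha_N)}\sup|v|^2.
\]

The functions $w$ and $X\cdot\nabla w$ are bounded Jacobi fields. By (W3),
\[
\Pi\big(aw+(Ox)\cdot\nabla w\big)=c_0\big(ap+(Ox)\cdot\nabla p\big),
\]
while $\Pi(\p_ew)-c_0\p_ep$ is homogeneous of degree $\ka$. We first choose $e$, and then $a$ and $O$, so that $X=e+Ox$ satisfies $\Pi(v-X\cdot\nabla w-aw)=0$. These quantities are bounded, because $c_0\ge C^{-1}$.
\end{proof}

\section{Improvement of flatness and uniqueness of blowups}\label{S:blow}

\begin{lemma}[Improvement of flatness]\label{L:flat}
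There is $C_0=C_0(n,N)$ such that for every $\rho\in(0,1/8)$ one can find $\ve_0>0$ with the following property. Suppose $u\in\Ss_K(B_1)$, $w\in\Ww$, and
\[
\sup_{B_1}|u-\bw|\le\ve\le\ve_0,\qquad K\le\ve_0\ve.
\]
Then there exist a rigid motion $T$ and a constant $c_*$, with $\sup_{B_1}|T(x)-x|+|c_*-1|\le C_0\ve$, such that
\[
|u\circ T-c_*\bw|\le C_0\,\ve\,\rho^{\ka+\alpha_N}\quad\text{in }B_{2\rho}.
\]
\end{lemma}

\begin{proof}
Fix $\rho$, and suppose that the conclusion fails for sequences $u^k$, $w^k$, $\ve_k\to0$ and $K_k=o(\ve_k)$. The value of $C_0$ will come from Corollary~\ref{C:exp}. By (W1) we may assume $w^k\to w\in\Ww$. Define
\[
v^k=\ve_k^{-1}(\hat u^k_i-w^k)\quad\text{in }\Cc_i\cap B_1,\qquad\text{so that }|v^k|\le1.
\]

We claim that a subsequence converges, locally uniformly in $B_1\setminus Z$, to a Jacobi field $v$. Let $B$ be a ball such that $2B\Subset B_1\setminus Z$ meets at most two cells, $\Cc_i$ and $\Cc_j$. Let $\sigma_k=\sum_{l\ne i,j}u^k_l$. As the supports are disjoint, this sum is also a maximum, so $\Delta\sigma_k\ge-CK_k$. In $2B$ we have $\sigma_k\le\ve_k$, and $\sigma_k=0$ wherever $w^k>\ve_k$. By (W1), the set $\{w^k\le\ve_k\}\cap2B$ has measure $O(\ve_k)$. The mean value inequality then gives $\sup_B\sigma_k=o(\ve_k)$.

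Now observe that
\[
u_i^k-u_j^k-\sigma_k=\hat u^k_i,\qquad u_i^k-u_j^k+\sigma_k=-\hat u_j^k.
\]
Up to errors $O(K_k)$, the first function is superharmonic and the second is subharmonic. By comparison, both are within $o(\ve_k)$ in $B$ of the harmonic function with boundary values $u^k_i-u^k_j$. Since $w^k(\one_{\Cc_i}-\one_{\Cc_j})$ is harmonic in $B$, the function $v^k(\one_{\Cc_i}-\one_{\Cc_j})$ is within $o(1)$ of a bounded harmonic function there. The claim follows.

Let $X$ and $a$ be given by Corollary~\ref{C:exp} for $v$ and $w$. Let $T_k$ be the flow of $-X$ at time $\ve_k$, and set
\[
D_k=\ve_k^{-1}\big|u^k-(1+a\ve_k)\,\bw^k\circ T_k^{-1}\big|.
\]
By (W1), $D_k$ is uniformly bounded in $B_{3/4}$. In the open cells it converges pointwise to $|v-X\cdot\nabla w-aw|$. By Lemma~\ref{L:dist}, $\Delta D_k\ge-o(1)$. The mean value inequality and dominated convergence give
\[
\limsup_{k\to\infty}\ \sup_{B_{3\rho}}D_k\le C\rho^{-n}\int_{B_{4\rho}}|v-X\cdot\nabla w-aw|\le C\rho^{\ka+\alpha_N},
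\]
with $C=C(n,N)$. For $C_0$ large, this is a contradiction.
\end{proof}

We now iterate the lemma, keeping the centers in a prescribed slice.

\begin{prop}\label{P:iter}
Let $0<\alpha<\alpha_N$. There is $\ve_1>0$ such that the following holds. Suppose $u\in\Ss_K(B_1)$, $w\in\Ww$, and
\begin{equation}\label{close}
K+\sup_{B_1}|u-\bw|\le\ve\le\ve_1.
\end{equation}
For every $|z|\le1/4$ there is a rigid motion $R_z$ with
\[
x_z:=R_z(0)=(g(z),z),\qquad|g(z)|+|DR_z-I|\le C\ve,
\]
such that, for each $0<r\le1/8$ and suitable $a_{z,r}>0$ and $w_{z,r}\in\Ww$,
\begin{equation}\label{scale}
\big|a_{z,r}^{-1}\,u(R_z(rx))-\bw_{z,r}(x)\big|\le C\ve r^\alpha\quad\text{for }x\in B_1.
\end{equation}
The point $x_z$ is a simplex point of order $N$. If $w=p$, there is $c_z=1+O(\ve)$ such that
\begin{equation}\label{rate}
|u(R_z(x))-c_zP(x)|\le C\ve|x|^{\ka+\alpha}\quad\text{for }|x|\le1/8.
\end{equation}
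\end{prop}

\begin{proof}
Let $r_k=\rho^k/4$ and $\ve_k=C_1\ve\rho^{k\alpha}$, with $\rho$ small and then $C_1$ large to be chosen. We construct rigid motions $R^k$ with $R^k(0)\in V\times\{z\}$, numbers $a_k>0$ and models $w_k$ such that
\begin{equation}\label{ind}
|a_k^{-1}u(R^k(r_k\,\cdot))-\bw_k|\le\ve_k\quad\text{in }B_1.
\end{equation}
For $k=0$ we take the translation by $(0,z)$ and use (W2). If $C_1\ge1/\ve_0$, then $Kr_k^2\le\ve_0\ve_k$ for all $k$. So, for $\ve_1$ small, Lemma~\ref{L:flat} applies to \eqref{ind} and produces $T$ and $c_*$.

The linear parts of $R^k$ and $T$ are within $C\ve$ of the identity; for $R^k$ this follows inductively from \eqref{incr} below. Hence there is a point $x'$ of the spine, with $|x'|\le C\ve_k$, such that $R^k(r_kT(x'))\in V\times\{z\}$. With $b=\sup_{B_\rho(x')}w_k\ge c\rho^\ka$, we set
\[
R^{k+1}(x)=R^k\big(r_kT(x'+x/r_k)\big),\qquad w_{k+1}=b^{-1}w_k(x'+\rho\,\cdot),\qquad a_{k+1}=c_*b\,a_k.
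\]
The error at step $k+1$ is at most $C_2\rho^{\alpha_N}\ve_k$, with $C_2$ independent of $\rho$. We fix $\rho$ so that $C_2\rho^{\alpha_N}\le\rho^\alpha$, and this closes the induction. Furthermore,
\begin{equation}\label{incr}
r_k^{-1}|R^{k+1}(0)-R^k(0)|+|DR^{k+1}-DR^k|\le C\ve_k.
\end{equation}

Thus $R^k$ converges to a rigid motion $R_z$, and $|R^k-R_z|\le C\ve_kr_k$ in $B_{r_k}$. Since the models are uniformly Lipschitz, \eqref{ind} holds in $B_{1/2}$ with $R_z$ in place of $R^k$ and $C\ve_k$ in place of $\ve_k$. By (W2) this gives \eqref{scale}.

By construction, $w_{z,r}$ is a normalized rescaling by the factor $r$ of $w$, centered at a point of the spine in $B_{1/2}$. Properties (W1)--(W3) then imply $w_{z,r}\to p$ uniformly in $B_1$ as $r\to0$. So $x_z$ is a simplex point. Finally, if $w=p$, then $w_k=p$ and $b=\rho^\ka$ at every step. Hence $a_kr_k^{-\ka}$ converges to some $c_z$ with error $O(\ve_k)$, and \eqref{rate} follows.
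\end{proof}

The affine maps $\ell_z=\pi\circ R_z^{-1}:\R^n\to V$ satisfy Whitney's compatibility condition.

\begin{lemma}\label{L:whitney}
In the setting of Proposition~\ref{P:iter}, if $2|x_z-x_{z'}|\le r\le1$, then
\[
|\ell_z-\ell_{z'}|\le C\ve r^{1+\alpha}\quad\text{in }B_r(x_z).
\]
In particular, $g$ is Lipschitz with constant $C\ve$.
\end{lemma}

\begin{proof}
We may assume $r\le1/8$, since $|\ell_z-\pi|\le C\ve$ in $B_2$. By symmetry we may also assume $a_{z,r}\le a_{z',r}$. Let $\delta=C\ve r^\alpha$ be the bound in \eqref{scale}, and use that estimate at both $z$ and $z'$ in $B_{r/2}(x_{z'})$. We find that, at a point where the $i$-th component of the model at $z'$ exceeds $2\delta$, the $i$-th component of the model at $z$ is positive.

Fix $i\ne j$. Choose an $(n-1)$-dimensional disc of radius $cr$ in $\ell_{z'}^{-1}(F_{ij})\cap B_{r/4}(x_{z'})$, at distance at least $cr$ from $\ell_{z'}^{-1}(Z)$. By (W1), its two translates by $\pm C\delta r$ in the normal direction lie in $\ell_z^{-1}(\Cc_i)$ and $\ell_z^{-1}(\Cc_j)$ respectively. So the affine function $(\ell_z)_i-(\ell_z)_j$ changes sign between them, in the same sense as $(\ell_{z'})_i-(\ell_{z'})_j$. Both functions have gradient of length $\sqrt2$. Hence they differ by at most $C\delta r$ in $B_r(x_z)$. These differences determine an element of $V$, and the estimate follows. The last assertion is obtained by evaluating at $x_{z'}$, where $\ell_{z'}$ vanishes.
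\end{proof}

\section{Structure of the free boundary}\label{S:structure}

Throughout this section we fix $0<\alpha<\min\{\alpha_2,\dots,\alpha_N\}$, see \eqref{alpha}. We say that a map $\Phi$ from an open set to $V$ is \emph{adapted} to $u$ if, in that set,
\[
\{u_i>0\}=\Phi^{-1}(\Cc_i)\quad\text{for }i\le N,\qquad u_i\equiv0\quad\text{for }i>N.
\]

\begin{thrm}[$\ve$-regularity]\label{T:eps}
There are $\bar\ve,C>0$, depending only on $n,N,\alpha$, with the following property. If $u\in\Ss_K(B_1)$, $w\in\Ww_N$ and
\[
K+\sup_{B_1}|u-\bw|\le\ve\le\bar\ve,
\]
then there is a map $\Phi:B_{1/50}\to V$ adapted to $u$, with
\[
\|\Phi-\pi\|_{C^{1,\alpha}(B_{1/50})}\le C\ve.
\]
Every zero of $u$ in $B_{1/50}$ is a simplex point of order at most $N$.
\end{thrm}

\begin{proof}
We argue by induction on $N$. Let $\Sigma=\{x_z\mid|z|\le1/4\}$ be the graph in Proposition~\ref{P:iter}. For $x=(y,z)$ we let $\delta(x)=|x-x_z|$. By Lemma~\ref{L:whitney}, $\delta$ is Lipschitz and comparable to the distance from $\Sigma$. On a ball of radius $s$ we use the norm
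\[
\|f\|^*=\sup|f|+s\sup|Df|+s^{1+\alpha}[Df]_\alpha.
\]

\medskip
\emph{Step 1: Local maps away from $\Sigma$.} We claim that for each $x=(y,z)\in B_{1/40}\setminus\Sigma$ there is an adapted map $\Phi_x$ on $B^x=B_{c\delta(x)}(x)$ such that
\begin{equation}\label{local}
\|\Phi_x-\ell_z\|^*\le C\ve\,\delta(x)^{1+\alpha}.
\end{equation}
Apply \eqref{scale} with $r=4\delta(x)$, and call $u^*$ the rescaled solution. It belongs to $\Ss_{Kr^2}(B_1)$ and is within $C\ve r^\alpha$ of $\bw_{z,r}$. The point $x$ corresponds to a point of the compact set
\[
E=\{\xi\in\R^n\mid|\xi|=1/4,\ |\pi\xi|\ge1/5\}.
\]
Given $\xi\in E$, let $I$ be the set of indices at which the coordinates of $\pi\xi$ are maximal, so that $|I|<N$. Choose $s=s(\xi)\le1/10$ such that $\max_{i\in I}y_i\ge s+\max_{j\notin I}y_j$ in $B_{2s}(\xi)$.

If $I=\{i\}$, then $u_i^*>0$ in $B_s(\xi)$ by (W1), provided $\bar\ve$ is small. So $\pi$ is adapted to $u^*$ there. Note that this is the only possibility when $N=2$.

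If $|I|\ge2$, let $\pi_I$ be the orthogonal projection onto the subspace $V_I\subset V$ of vectors supported in $I$. After normalization and an orthogonal change of variables, $w_{z,r}(\xi+s\,\cdot)$ belongs to $\Ww_{|I|}$. By (W1) the normalizing factor is bounded below in terms of $\xi$ alone. The inductive hypothesis gives a map $\Psi:B_{s/50}(\xi)\to V_I$, adapted to the phases of $u^*$ with indices in $I$, with $\|\Psi-\pi_I\|^*\le C(\xi)\ve r^\alpha$. It also shows that all zeros of $u^*$ in this ball are simplex points. The map $\Psi+\pi-\pi_I$ has the same differences of coordinates in $I$ as $\Psi$. By the choice of $s$, its largest coordinate has index in $I$. Hence it is adapted to $u^*$.

We cover $E$ with finitely many balls $B_{s(\xi)/100}(\xi)$ and scale back. This proves the claim. Together with Proposition~\ref{P:iter}, it also proves the last assertion of the theorem.

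\medskip
\emph{Step 2: Gluing.} Select points $x_a\in B_{1/40}\setminus\Sigma$ such that the balls $B^{x_a}$ have bounded overlap and their halves cover $B_{1/50}\setminus\Sigma$. Let $\{\zeta_a\}$ be a subordinate Whitney partition of unity, with $|D^k\zeta_a|\le C\delta(x_a)^{-k}$ for $k\le2$; see \cite[Chapter VI]{St}. In $B_{1/50}$ define
\[
\Phi=\sum_a\zeta_a\Phi_{x_a}\quad\text{off }\Sigma,\qquad\Phi=0\quad\text{on }\Sigma.
\]

We check that $\Phi$ is adapted. On $\Sigma$ we have $u=0$ by \eqref{scale}, so let $x\notin\Sigma$. If $u_i(x)>0$, all the values $\Phi_{x_a}(x)$ lie in the convex set $\Cc_i$, and so does $\Phi(x)$. Suppose instead that $u(x)=0$. Each $\Phi_{x_a}$ is a submersion, so $\Phi_{x_a}(x)\in\overline{\Cc_i}$ if and only if $x\in\overline{\{u_i>0\}}$. Therefore there are $i\ne j$ such that all the values $\Phi_{x_a}(x)$ lie in the convex set $\overline{\Cc_i}\cap\overline{\Cc_j}$. Then $\Phi(x)$ belongs to no cell.

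\medskip
\emph{Step 3: Estimates.} Let $x=(y,z)\notin\Sigma$. Near $x$ we write $\Phi-\ell_z=\sum\zeta_a(\Phi_{x_a}-\ell_z)$. By \eqref{local} and Lemma~\ref{L:whitney},
\begin{equation}\label{glued}
\|\Phi-\ell_z\|^*\le C\ve\,\delta(x)^{1+\alpha}\quad\text{on }B_{c'\delta(x)}(x)\cap B_{1/50},
\end{equation}
for some $c'>0$. Using Lemma~\ref{L:whitney} again, we find $|\Phi(x')-\ell_z(x')|\le C\ve|x'-x_z|^{1+\alpha}$ for all $x'\in B_{1/50}$. So $\Phi$ is differentiable on $\Sigma$, with $D\Phi(x_z)=D\ell_z$.

Now let $x=(y,z)$ and $x'=(y',z')$. If $|x-x'|<c'\delta(x)$, then \eqref{glued} gives $|D\Phi(x)-D\Phi(x')|\le C\ve|x-x'|^\alpha$. Otherwise $\delta(x)$, $\delta(x')$ and $|x_z-x_{z'}|$ are all at most $C|x-x'|$. The same bound then follows by inserting $D\ell_z$ and $D\ell_{z'}$. Since $|\ell_z-\pi|\le C\ve$ in $B_1$, the proof is complete.
\end{proof}

We are ready to state our main result. It applies in particular to the solutions of \eqref{sys}.

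\begin{thrm}[Structure of the free boundary near a simplex junction]\label{T:structure}
Let $n\ge2$, $2\le N\le n+1$ and $u\in\Ss_K(\Omega)$. Suppose that $x_0\in\Omega$ is a simplex point of order $N$. Then, after relabeling the phases, the following hold.
\begin{itemize}
\item[(i)] The blowup at $x_0$ is unique. More precisely, there are $c_0>0$ and an orthogonal matrix $O$ such that, for some $C_u>0$ and all small $x$,
\[
|u(x_0+Ox)-c_0P_N(x)|\le C_u|x|^{\ka_N+\alpha}.
\]
\item[(ii)] Only the first $N$ phases are present near $x_0$. There is a $C^{1,\alpha}$ diffeomorphism from a neighborhood of $x_0$ to a neighborhood of $0$ under which $\{u_i>0\}$ corresponds to $\Cc_i\times\R^{n-N+1}$, for $i=1,\dots,N$.
\item[(iii)] Every free boundary point near $x_0$ is a simplex point. For $2\le k\le N$, those of order $k$ form a $C^{1,\alpha}$ manifold of dimension $n-k+1$.
\end{itemize}
\end{thrm}

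\begin{proof}
After a rotation, for large $k$ the function $a_k^{-1}u(x_0+r_k\,\cdot)$ satisfies the assumptions of Proposition~\ref{P:iter} and Theorem~\ref{T:eps} with $w=p$. All $N$ phases accumulate at the origin, so $\Phi(0)=0$. The map $x=(y,z)\mapsto(\Phi(x),z)$ is $C^1$-close to the identity, and this gives (ii). It also shows that the origin is the only point of the slice $\{z=0\}$ at which all $N$ phases accumulate. Hence it is the point $x_z$ with $z=0$, and (i) follows from \eqref{rate}.

By Theorem~\ref{T:eps}, all nearby zeros are simplex points. By (ii), applied at such a point, its order is the number of phases accumulating there. Thus the points of order $k$ form the preimage, under the submersion $\Phi$, of the set where exactly $k$ coordinates are maximal. This proves (iii).
\end{proof}

\begin{rmrk}
Simplex junctions cannot be removed by small perturbations. Let $u\in\Ss_0(B_1)$ be continuous up to the boundary, with $|u-P_N|\le\bar\ve$ on $\p B_1$. By Lemma~\ref{L:dist} the same bound holds in $B_1$. Theorem~\ref{T:eps} then shows that $u$ has a simplex junction of order $N$ near the origin.
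\end{rmrk}

\begin{rmrk}
Theorem~\ref{T:structure} assumes that one blowup is a simplex junction. We do not classify the other homogeneous solutions, and we do not claim that $\ka_N$ is the least homogeneity at which $N$ phases can meet.
\end{rmrk}

\section{Appendix}\label{S:app}

Here we give the two proofs that were postponed.

\begin{proof}[Proof of Lemma~\ref{L:gap}]
We use two results of Brascamp and Lieb \cite{BL}. The first is that the Dirichlet ground state of $-\Delta+|y|^2/4$ in a convex set is the product of $e^{-|y|^2/4}$ and a log-concave function. In our case it gives
\[
H=-2D^2\log p\ge0\quad\text{in }\Cc_1.
\]
The second is the variance inequality, see also \cite{BoL}. If $d\varrho=e^{-U}dy$ is a probability measure on an open convex set, with $U\in C^2$ and $D^2U>0$, then for smooth $g\in L^2(\varrho)$
\[
\operatorname{Var}_\varrho(g)\le\int\langle(D^2U)^{-1}\nabla g,\nabla g\rangle\,d\varrho.
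\]

The cone $\overline{\Cc_1}$ contains no line. For each $\theta$ in the interior of its dual cone, the function $\log p-\theta\cdot y$ attains a maximum in $\Cc_1$. So the range of $\nabla\log p$ has interior points, and $\det H\not\equiv0$ by Sard's theorem. By analyticity, $H>0$ almost everywhere.

Let $\varphi$ be a Dirichlet eigenfunction orthogonal to $p$, with eigenvalue $\lambda$. Let $g=\varphi/p$, and let $\varrho$ be the normalization of $p^2\gamma$ on $\Cc_1$. Then $g$ is not constant, it has zero mean, and
\[
\int g^2\,d\varrho\le\int\langle(I+H)^{-1}\nabla g,\nabla g\rangle\,d\varrho<\int|\nabla g|^2\,d\varrho=(\lambda-\ka)\int g^2\,d\varrho.
\]
Hence $\lambda>\ka+1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:gaffney}]
Using cutoffs near $Z$ and at infinity, one approximates a relative form in $H^1(\Cc_1,\gamma)$ by smooth relative forms with compact support disjoint from $Z$. Such forms belong to the domain of $d$, as one sees by extending by zero, translating and mollifying near the faces. They also belong to the domain of $d^*$. For them, \eqref{weitz} follows by integration by parts from the identity $dd^*+d^*d=L+k$. No boundary term appears, because the faces are flat and their normals are orthogonal to $y$. By closure, every relative form lies in both domains and satisfies \eqref{weitz}.

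For the converse we use the following theorem, see \cite{M}. On a bounded convex domain, an $L^2$ form with $L^2$ differential and codifferential, and with vanishing tangential part, has coefficients in $H^1$.

Let $\xi$ be in the domains of $d$ and $d^*$. Take a cutoff $\zeta_R\in C_c^\infty(B_{2R})$ equal to $1$ on $B_R$, with $|\nabla\zeta_R|\le C/R$. The Gaussian weight is smooth and positive, so the theorem applies to $\zeta_R\xi$ in $\Cc_1\cap B_{2R}$. It shows that $\zeta_R\xi$ is relative. We apply \eqref{weitz} to this form and let $R\to\infty$, obtaining $\nabla\xi\in L^2(\Cc_1,\gamma)$. Thus $\xi$ is relative.
\end{proof}

\end{document}
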